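\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{rmks}{Remarks}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}

\title{Some cases of the Zilber--Pink conjecture\\ for curves beyond Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study one-parameter families of smooth projective varieties over a number field that have full symplectic or orthogonal monodromy and a degenerate fiber. For their exceptional fibers we prove a height bound of Andr\'e's type with an explicit exponent, often smaller than $1$. Compared with a $p$-adic lower bound, it gives finiteness theorems without isogeny estimates or point counting.

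We deduce the Zilber--Pink conjecture, for all absolute Hodge tensors, for such families of hypersurfaces of large degree and any dimension at least $2$ with a tropically smooth degeneration. We also show that on a non-complete Hodge generic curve in $\mathcal A_g$, with $g$ large, all but finitely many algebraic points with endomorphism ring $\Z$ satisfy the Mumford--Tate conjecture.
\end{abstract}

\section{Introduction}

Our starting point is a theorem of Andr\'e.

\begin{theorem}[\cite{andre}, Ch.~X]
Let $A\to S$ be an abelian scheme of odd relative dimension $g>1$ over a curve, defined over a number field $K$. Suppose that its geometric generic fiber is simple and that it has purely toric reduction at some boundary point. Then there are $c_1,c_2$ such that $h(s)\le c_1[K(s):K]^{c_2}$ whenever $\End^0(A_s)$ does not embed in $M_g(\Q)$.
\end{theorem}

Daw and Orr \cite{do1,do2} turned bounds of this shape into cases of the Zilber--Pink conjecture for curves in $\mathcal A_g$, and Papas \cite{papas} extended them to partially toric degenerations. In December 2026, OpenAI \cite{openai} posted a proof of the conjecture for all mixed Shimura varieties, shortly after an announcement by Alp\"oge.

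Klingler \cite{klingler} has formulated the conjecture for arbitrary variations of Hodge structure. In that generality Baldi, Klingler and Ullmo \cite{bku} treat loci of positive dimension, and Klingler and Tayou \cite{kt} treat bases not defined over $\bar\Q$. Cadoret and Tamagawa \cite{ct} prove finiteness on curves for points of bounded degree. What remains is the case of isolated points of unbounded degree.

Andr\'e's method does give polynomial height bounds for some of these points \cite{papas2,urbanik}. However, the passage from heights to finiteness uses the estimates of Masser and W\"ustholz, which concern abelian varieties. Our aim is to replace that step.

\subsection{Main results}

Let $S'$ be a smooth projective curve over a number field $K$, let $S\subset S'$ be open, and let $s_0\in S'\setminus S$. Let $f:X\to S$ be smooth and projective, and let $V$ be the primitive part of $R^wf_*\Q$, with Hodge numbers $h^{a,b}$. Put $G=\mathrm{Sp}(V)$ if $w$ is odd and $G=\mathrm{SO}(V)$ if $w$ is even. Let $\g$ be its Lie algebra and $\gamma=\dim\g$.

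\begin{defn}
The family is \textbf{admissible} if the Zariski closure of its monodromy group contains $G$, its local monodromy at $s_0$ has infinite order, and $\sum_{a>b}h^{a,b}\ge5$.
\end{defn}

Let $p$ be a prime. Galois groups act on the $p$-adic realization of $V$ by similitudes. For $s\in S(\bar\Q)$ let $\g_{s,p}\subset\g_{\Q_p}$ be the Lie algebra, modulo scalars, of the image of $\Gal(\bar K/K(s))$. Let $z=z_p$ be the dimension, modulo scalars, of the image of the decomposition group at $s_0$. Thus $z$ measures the size of the Galois group of the limit. We write $d=[K(s):K]$.

\begin{theorem}\label{height}
Fix an admissible family and a prime $p$. There is a constant $C$ with the following property. If $\g_{s,p}$ lies in a subalgebra of dimension $m$ and codimension $n>z$, then
\[
h(s)\le C\,d^{\,\min(z,2m)/(n-z)}\log(2d).
\]
\end{theorem}

Call a proper subalgebra $\m\subset\g_{\Q_p}$ \textbf{special} if it is the Lie algebra of a reductive subgroup and equals its own normalizer. The Lie algebra of any proper reductive subgroup lies in a special one: add a Cartan subalgebra of its centralizer. Over an algebraically closed field there are finitely many conjugacy classes of special subalgebras, because this holds for their derived algebras.

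A \textbf{Hodge element} is a semisimple element of $\g$, over an extension field, with eigenvalues $(a-b)/2$ of multiplicities $h^{a,b}$ on $V$. For special $\m$ put $m=\dim\m$ and $n=\gamma-m$. Let $c$ be the least number of positive eigenvalues, with multiplicity, that a Hodge element of $\m$ has on $\g/\m$.

Let $\check D$ be the $G$-orbit of the Hodge filtration. The flags defined by Hodge elements of $\m$ form a subvariety $\check D_\m\subset\check D$ of codimension at least $c$. The unlikely intersections on a curve are those with $c\ge2$.

\begin{defn}
A point $s\in S(\bar\Q)$ is \textbf{strongly exceptional at $p$} if $\g_{s,p}$ lies in a special subalgebra with $n>z$ and
\begin{equation}\label{strong}
\frac{\min(z,2m)}{n-z}<\frac{2c-1-n/c}{n}.
\end{equation}
\end{defn}

The name comes from \cite{papas}, where the condition is different.

\begin{theorem}\label{main}
For every admissible family there is a set of primes $p$ of positive density such that, for each of them, only finitely many points of $S(\bar\Q)$ are strongly exceptional at $p$.
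\end{theorem}

\subsection{Towards the Zilber--Pink conjecture}

Inequality \eqref{strong} holds when either the fiber or the limit has a small Galois group. In the second situation it can hold for every special subalgebra at once.

Consider a family of smooth hypersurfaces $\sum_\alpha a_\alpha x^\alpha=0$ of degree $k$ in $\mathbb P^{w+1}$, with $a_\alpha\in K(S)^\times$. It is \textbf{tropically smooth} at $s_0$ if the function $\alpha\mapsto\mathrm{ord}_{s_0}a_\alpha$ induces a unimodular triangulation of the Newton simplex. This is the large complex structure limit of mirror symmetry, and it plays the role of purely toric reduction.

\begin{theorem}\label{hyper}
For each $w\ge2$ there is $k_0(w)$ such that the following holds for $k\ge k_0(w)$. Take a family of smooth hypersurfaces of degree $k$ in $\mathbb P^{w+1}$ over a curve, defined over $\bar\Q$. Suppose that the Zariski closure of its monodromy contains $G$ and that it is tropically smooth at some boundary point.

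Then, for all but finitely many $s\in S(\bar\Q)$, every absolute Hodge class in every tensor power of $V_s$ is fixed by $G$.
\end{theorem}

So, outside a finite set, no power of $X_s$ carries an exceptional algebraic class. Our second application is to the curves considered in \cite{papas}, with no condition on the boundary stratum.

\begin{theorem}\label{ag}
There is an absolute constant $g_0$ such that the following holds for $g\ge g_0$. Let $Z\subset\mathcal A_g$ be a Hodge generic curve over $\bar\Q$ whose closure meets the Baily--Borel boundary.

Then, for all but finitely many $s\in Z(\bar\Q)$ with $\End(A_s)=\Z$, the adelic Galois image of $A_s$ is open in $\mathrm{GSp}_{2g}(\hat\Z)$. In particular these $A_s$ satisfy the Mumford--Tate conjecture.
\end{theorem}

\begin{rmks}
1. By \cite{openai}, only finitely many points of $Z$ have $\End(A_s)\ne\Z$. So the image is open at all but finitely many points of $Z(\bar\Q)$. We use \cite{openai} nowhere else. The content of Theorem \ref{ag} lies in the infinitely many dimensions left open by Pink \cite{pink}, where the exceptional points are not known to lie on special subvarieties.

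2. Curves as in Theorem \ref{hyper} are plentiful. Choose a toric compactification of the space of coefficients with a boundary divisor that corresponds to a unimodular triangulation. A general very ample complete intersection curve meets this divisor, and it has full monodromy by \cite{beauville} and the Lefschetz theorem.

3. We do not prove Klingler's conjecture for all curves. We need a degeneration and inequality \eqref{strong}, and we say nothing about Hodge classes that fail to be absolute.
\end{rmks}

\subsection{Outline of the paper}

In Section 2 we apply the arithmetic Hodge index theorem on the $p$-adic tower of covers of $S$. The tower is the one used in \cite{ct}, and Green functions supported on discs come from Bost \cite{bost}. In Section 3 we prove Theorem \ref{height}. The argument is a form of Runge's method, and the use of inertia at finite places follows Andr\'e.

In Section 4 we show that exceptional points have bounded local degree at $p$. This combines Stepanov's method with a computation modulo $p^2$ in the style of Raynaud and Buium \cite{buium}, and uses the density of period maps as in Lawrence and Venkatesh \cite{lv}. In Section 5 we deduce that conjugates cluster in the tower, which forces a large height. The model for this step is the bound of Bombieri and Zannier \cite{bz} for totally $p$-adic numbers. Section 6 contains the applications.

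Constants may depend on the family and on $p$. They never depend on $s$, on $\m$, or on the level $j$ introduced below.

\section{General background on the tower of covers}

\subsection{Setting}

Since $\g$ is absolutely simple, the geometric $p$-adic monodromy group is open in $G^{\rm ad}(\Q_p)$. Choose an open subgroup $\G=\exp\mathfrak L$ of it, where $\mathfrak L$ is a lattice with $[\mathfrak L,\mathfrak L]\subset p^2\mathfrak L$. Put $\G_j=\G/\exp(p^j\mathfrak L)$, a group of order $p^{j\gamma}$.

After enlarging $K$ we obtain geometrically connected smooth projective curves $Y_j\to Y_0\to S'$ over $K$, with $Y_j\to Y_0$ Galois of group $\G_j$. We lift $s$ and $s_0$ to $Y_0$, which changes degrees and heights by bounded factors.

A compatible system $y$ of lifts of $s$ defines
\[
\rho_y:\Gal(\bar K/K(s))\to\G,\qquad \sigma y=\rho_y(\sigma)^{-1}y .
\]
Suppose that the Lie algebra of the image lies in $\m$. Then the image lies in the group $\M=\exp(\m\cap\mathfrak L)$, whose image $\M_j$ in $\G_j$ has order $p^{jm}$. Let $D\subset Y_j$ be the union of the Galois conjugates of $\M_jy$. It is a reduced divisor over $K$, and
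\[
\deg D=d\,p^{jm}.
\]

\subsection{Discs}

Choose a non-constant function $x$ on $Y_0$ with $x(s_0)=0$. Let $\B\subset\mathbb P^1$ be a finite set containing $0$, $\infty$, the branch values of $x$, and the images of the points over $S'\setminus S$. We may assume that $x^{-1}(\B)$ consists of $K$-points. At each such point $b$ we take as local parameter $q_b$ a root of $x-x(b)$, or of $1/x$.

We discard the finitely many $s$ with $x(s)\in\B$, and put $h=\max(1,h(x(s)))$. For a place $v$ let
\[
\delta_v(a)=\min_{b\in\B\setminus\infty}|a-b|_v .
\]
Finally put $\vartheta=p/(p-1)$.

\begin{lemma}\label{discs}
There are $0<r_v\le1$, equal to $1$ for almost all $v$, with the following properties. Put $r_{v,j}=r_v|p|_v^{j\vartheta}$ if $v\mid p$, and $r_{v,j}=r_v$ otherwise.
\begin{enumerate}
\item For $a\notin\B$, the preimage in $Y_j$ of the disc $|x-a|_v<r_{v,j}\delta_v(a)$ is a disjoint union of discs, each mapped isomorphically.
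\item For $b\in x^{-1}(\B)$, the parameter $q_b$ identifies a neighborhood of $b$ with the disc $|q_b|_v<r_v$. The preimage in $Y_j$ of $|q_b|_v<r_{v,j}$ is a disjoint union of discs with coordinate $q_b^{1/e}$, where $e\le p^j$ is the ramification index.
\end{enumerate}
\end{lemma}

\begin{proof}
Archimedean places are clear. Take $j=0$. At almost all finite places the claim follows from tame good reduction. At the remaining ones, (1) follows from \cite{dr} and (2) from the implicit function theorem.

If $v\nmid p$, torsors under a $p$-group are trivial on discs and of Kummer type on punctured discs. This gives the claim for all $j$.

Let $v\mid p$. A $\Z/p$-torsor on a closed disc is obtained by extracting a $p$-th root of a unit. By the binomial series it splits on the open disc of relative radius $|p|_v^\vartheta$. The kernel of $\G_{j+1}\to\G_j$ is central and isomorphic to $(\Z/p)^\gamma$, so (1) follows by induction.

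For (2), compare the tower with the torsor induced from the Kummer tower of $q_b$ by the local monodromy. The two are isomorphic over the Laurent series field. Suppose that this isomorphism converges at level $j$ on a punctured disc. Its lifts to level $j+1$ form a $(\Z/p)^\gamma$-torsor that is unramified at the origin, so the same induction applies.
\end{proof}

\subsection{The index inequality}

We use adelic intersection numbers and sums over places, normalized to be invariant under field extension. Give a point a disc $|u|_v<1$ centered at it for every $v$. This defines an adelic divisor, with Green function $-\log|u|_v$ on the disc and $0$ outside. Its curvature is a probability measure on the boundary of the disc. Two such divisors attached to distinct points have non-negative intersection.

For $y\in Y_j(\bar K)$ over a conjugate of $s$, we use the disc $B_v(y)$ of $x$-radius $r_{v,j+1}\delta_v(x(y))$, and call the resulting divisor $\bar y$. For $j\ge1$ we have
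\begin{equation}\label{self}
\bar y^2=\sum_v\log\bigl(r_{v,j+1}\delta_v(x(y))\bigr)\ge-C(h+j).
\end{equation}
Let $\bar A$ be the pullback by $x$ of $\mathcal O(1)$ with its Weil metric. Then $\bar A^2=0$ and $0\le\bar A\cdot\bar y\le Ch$.

\begin{lemma}\label{index}
Let $P$ be a reduced divisor on $Y_j$ lying over conjugates of $s$, with $\deg P\le p^{j\gamma}$, and put $\bar P=\sum_{y\in P}\bar y$. Let $Q$ be an adelic divisor with $\bar A\cdot Q=0$ and $\deg Q\ge0$. Then
\[
\bar P\cdot Q\ll\frac{h\deg P\,\deg Q}{p^{j\gamma}}+\Bigl((h+j)\deg P\cdot|Q^2|\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
By the theorem of Faltings and Hriljac, in the forms of \cite{bost,yz}, the intersection form is negative semi-definite in degree zero. Put
\[
P^0=\bar P-\frac{\deg P}{\deg A}\bar A,\qquad Q^0=Q-\frac{\deg Q}{\deg A}\bar A .
\]
Then $(Q^0)^2=Q^2$ and $P^0\cdot Q^0=\bar P\cdot Q-(\bar A\cdot\bar P)\deg Q/\deg A$. By \eqref{self} and the non-negativity of the cross terms, $-(P^0)^2\ll(h+j)\deg P$. Now apply Cauchy--Schwarz.
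\end{proof}

\section{Height bounds}

Write $q=q_{s_0}$. Let $\lambda_v$ be $\log(r_v/|q|_v)$ on the disc about $s_0$ and $0$ elsewhere. These functions are local heights for $s_0$. Let $\Sigma$ be a finite set of places of $K$ that contains the archimedean places, those over $p$, those with $r_v<1$, and those of bad reduction for our data.

\subsection{The places of good reduction}

\begin{lemma}\label{finite}
If $\m\ne\g$, then $\sum_{v\mid\Sigma}\lambda_v(s)\ge h/C-C$.
\end{lemma}

\begin{proof}
Fix a compatible system $c_0$ of points over $s_0$, and let $N\ne0$ span the Lie algebra of its inertia group. Let $v\nmid\Sigma$ satisfy $\lambda_v(s)>0$. Then $y$ lies in the discs about $gc_0$, for some $g\in\G$.

By Abhyankar's lemma, on these discs the tower is the Kummer tower of $q$ over the maximal unramified extension of $K_v$. As $|q(s)|_v<1$, the inertia group at $v$ acts on $y$ through an open subgroup of the inertia group of $gc_0$. Hence $\Ad(g)N\in\m$.

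The adjoint representation is irreducible, so the $g$ with this property form a closed set of measure zero. By compactness of the Grassmannian there is a level $j_0$, independent of $\m$, at which they fill at most a quarter of $\G_{j_0}$.

Let $E_0$ be the corresponding part of the pullback of $s_0$ to $Y_{j_0}$. There are finitely many possibilities for $E_0$. Comparing heights on the fixed curve $Y_{j_0}$ gives
\[
\sum_{v\nmid\Sigma}\lambda_v(s)\le h_{E_0}(y)+C\le\tfrac12\sum_v\lambda_v(s)+C .
\]
The full sum $\sum_v\lambda_v(s)$ is an ample height of $s$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{height}}

Let $E$ be the Galois orbit of $c_0$ in $Y_j$, each point counted with its ramification index $e$ over $Y_0$. Its stabilizer in $\G_j$ is the image $\Pi$ of the decomposition group, and $\deg E=|\Pi|\ll p^{jz}$.

Use the discs of Lemma \ref{discs}(2) to define $\bar E$. Then $\bar A\cdot\bar E=0$. Each point, with its multiplicity, has self-intersection $e\sum_v\log r_{v,j}\ge-Cje$. So any sum $Q$ of distinct translates of $\bar E$ satisfies $|Q^2|\ll j\deg Q$.

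Let $\Gamma$ be the set of $g\in\G_j$ such that, at some place over $\Sigma$, a point of $D$ lies in a disc of $g\bar E$. The divisors $D$ and $gE$ are Galois stable. Hence each place of $K(s)$ over $\Sigma$ contributes at most one double coset $\M_jg\Pi$ to $\Gamma$, and
\[
|\Gamma|\ll d\,p^{jm}|\Pi|\ll d\,p^{j\gamma}p^{-j(n-z)}.
\]

We shall take $j\ll\log(2d)$, so we may assume $h\ge C_1j$ for a large constant $C_1$. Put $Q=\sum_{g\in\Gamma/\Pi}g\bar E$. Shrinking $r_v$ to $r_{v,j}$ costs $O(j)$ in Lemma \ref{finite}. Therefore
\begin{equation}\label{large}
\bar D\cdot Q\gg h\deg D .
\end{equation}

First take the least $j$ with $p^{j(n-z)}\ge C_2d$. Apply Lemma \ref{index} to $D$ and $Q$, where $\deg Q=|\Gamma|$. For $C_2$ large, the first term of that lemma is absorbed by \eqref{large}. We get $(h\deg D)^2\ll h\deg D\cdot j|\Gamma|$, and so
\[
h\ll j|\Pi|\ll d^{z/(n-z)}\log(2d).
\]

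Next take the least $j$ with $p^{j(n-z)}\ge C_2d^2$, and translate $D$ instead of $E$. The divisor $P=\sum_{g\in\M_j\backslash\Gamma}g^{-1}D$ is reduced, of degree $d|\Gamma|\le p^{j\gamma}$. By \eqref{large},
\[
\bar P\cdot\bar E=|\Pi|\,p^{-jm}\,\bar D\cdot Q\gg hd|\Pi| .
\]
Lemma \ref{index} for $P$ and $\bar E$ now gives $(hd|\Pi|)^2\ll hd|\Gamma|\cdot j|\Pi|$. Hence
\[
h\ll jp^{jm}\ll d^{2m/(n-z)}\log(2d).
\]
This proves the theorem. \qed

\section{Exceptional points at a $p$-adic place}

\subsection{Setting}

Let $W$ be the space of endomorphisms of $\g$ of trace zero. It has no non-zero $G$-invariants. Its weight is $0$, and its Hodge filtration jumps in $[-2w,2w]$. We use the same letter for its realizations.

We make a finite base change and a finite extension of $K$, both independent of $p$. After this, $f$ is semistable over $S'$, the monodromy lies in $G$, and $\det V$ is a Tate twist of the trivial representation. Lemma \ref{stepanov} will enlarge $K$ once more.

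From now on $p$ is a sufficiently large prime that splits completely in $K$, and we fix an embedding $K\subset\Q_p$. We use two standard facts about the logarithmic de Rham bundle $(W,\nabla,F)$ over $\Z_p$.

\begin{enumerate}
\item[(A)] A local coordinate $u$, with Frobenius lift $u\mapsto u^p$, gives a horizontal Frobenius $\Phi$. At a boundary point we take $u$ to vanish there. If $W=\bigoplus W^i$ splits $F$, then $\Phi=A\circ\bigoplus p^i$, with $A$ integral and invertible \cite[Theorem 6.2]{faltings1}. The map $\Phi$ respects the polarization, and by \cite{km} the determinant. So it commutes with all $G$-equivariant maps defined over $K$ between tensor constructions on $W$.

\item[(B)] Let $s\in S(\bar\Q_p)$. A vector in the \'etale fiber $W_s$ that is fixed by an open subgroup of the local Galois group gives a horizontal section $t$ on the residue disc of $s$. This section is defined over a finite unramified extension, and
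\[
\Phi t=t,\qquad t(s)\in F^0 .
\]
The construction is compatible with tensor operations. This is the semistable comparison theorem \cite{tsuji,faltings2}. On a boundary disc no logarithms occur, because the monodromy operator kills $t$.
\end{enumerate}

For a residue disc $\Delta$, let $T_\Delta$ be the finite-dimensional $\Q_p$-space of $\Phi$-fixed horizontal sections defined over finite unramified extensions. Let $L_\Delta$ be a finite unramified field over which $\Delta$, its parameter and $T_\Delta$ are defined. Let $\mathcal Z\subset S(\bar\Q_p)$ be the set of $s$ with $t(s)\in F^0$ for some non-zero $t\in T_\Delta$.

\begin{prop}\label{local}
The set $\mathcal Z$ lies in $S(L)$ for some finite extension $L/\Q_p$.
\end{prop}

\subsection{Two general position lemmas}

\begin{lemma}\label{codim}
For $0\ne t\in W$, the set $\{F\in\check D: t\in F^0W\}$ has codimension at least $2$. The same holds in large characteristic.
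\end{lemma}

\begin{proof}
The $t$ for which the claim fails form a closed $G$-stable subset of $\mathbb P(W)$. If it is non-empty, it contains a highest weight vector, of some weight $\lambda\ne0$. For this vector our set is a union of Schubert cells.

The cells of codimension at most $1$ correspond to $-\mu$ and to the $-s_\alpha\mu$, where $\mu$ is a dominant Hodge element and $\alpha$ is a simple root. So it suffices to show that $\mu$ and every $s_\alpha\mu$ pair positively with each fundamental weight.

Write $\mu=(\mu_1,\dots,\mu_r)$ with $\mu_1\ge\dots\ge\mu_{r-1}\ge|\mu_r|$. By admissibility $r\ge5$ and $\mu_3>0$. A simple reflection swaps at most two adjacent entries, and changes signs only among the last two.

Up to positive factors, the fundamental weights are the sums of the first $i$ entries, possibly with the sign of the $r$-th entry reversed. For $i\le r-2$ all terms are non-negative and the first is positive. For $i\ge r-1$ the sum is at least $\mu_1+\mu_2+\mu_3-2\mu_3>0$.

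The last assertion follows from semicontinuity of fiber dimension.
\end{proof}

Let $\F$ be a separable algebraic extension of $\bar\F_p(S)$. Taylor expansion by $\nabla$ with respect to an \'etale coordinate turns the Hodge flag into a point $F(\epsilon)\in\check D(\F[\epsilon]/\epsilon^p)$.

\begin{lemma}\label{dense}
Fix $B$. For $p$ large, no non-zero form of degree at most $B$ on $\check D_{\bar\F}$ vanishes at $F(\epsilon)$.
\end{lemma}

\begin{proof}
In characteristic zero the local period map has Zariski dense image in $\check D$, because the closure of the image is stable under monodromy; see \cite[\S3]{lv}. So the Wronskian along it of a basis of the forms of a given degree is a non-zero rational function on $S$. It involves boundedly many derivatives, and it stays non-zero modulo large $p$.
\end{proof}

\subsection{Degrees within a residue disc}

\begin{lemma}\label{stepanov}
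For each residue disc $\Delta$, the degree $[L_\Delta(s):L_\Delta]$ is bounded on $\mathcal Z\cap\Delta$. For all but finitely many $\Delta$ it is at most a constant independent of $p$.
\end{lemma}

\begin{proof}
\emph{Auxiliary polynomials.} This step takes place over $\bar\Q(S)$, before $p$ is chosen. Let $\mathcal K\subset W$ be an irreducible closed $G$-stable cone of dimension $a>0$, viewed as a horizontal subvariety of the bundle $W$. By Lemma \ref{codim} and homogeneity, $\dim(\mathcal K\cap F^0)\le a-2$.

The forms of degree $k$ on $\mathcal K$ form a connection of rank $\gg k^{a-1}$. Their restrictions to the reduced cone $\mathcal K\cap F^0$ span a space of dimension $O(k^{a-3})$.

We ask for a form $P$ such that $\nabla^iP$ vanishes on $\mathcal K\cap F^0$ for all $i<T:=8wk$. Once the conditions for smaller $i$ hold, the condition for $i$ is linear over $\bar\Q(S)$. So there are $O(k^{a-2})$ linear conditions in all, and a solution $P\ne0$ exists for large $k$.

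The subconnection generated by $P$ comes from a subrepresentation $\mathcal S$ of $G$, of some rank $R$. Evaluation defines an equivariant map $\tau:\mathcal K\to\mathcal S^\vee$ of degree $k$. Its zero set is a smaller $G$-stable cone.

Start with $\mathcal K=W$, and repeat the construction on the components of each zero set. We obtain a finite list such that every $t\ne0$ lies in some $\mathcal K$ with $\tau(t)\ne0$. Enlarge $K$ so that the whole list is defined over it.

\emph{Counting zeros.} Let $s\in\mathcal Z\cap\Delta$, with section $t$. Choose a member of the list with $\tau=\tau(t)\ne0$. Let $u$ be the parameter on $\Delta$, and let $\|\cdot\|_r$ be the Gauss norm on $|u|=p^{-r}$.

Multiply $P$ by a function so that it is integral on $\Delta$. For large $p$, its Wronskian in $\mathcal S$ with respect to $u\,d/du$ is non-zero modulo $p$. Let $i_0$ be the order at $u=0$ of the reduction. For all but finitely many $\Delta$ we have $i_0=R(R-1)/2$.

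Put $\varphi(u)=\langle P,\tau\rangle$. The operator $u\,d/du$ does not increase Gauss norms, so Cramer's rule gives
\[
p^{-i_0r}\|\tau\|_r\le\|\varphi\|_r\le\|\tau\|_r .
\]
By (A) we have $\tau(u)=\Phi(u)\tau^\sigma(u^p)$, with $\sigma$ the Frobenius of the coefficients. Therefore $\|\tau\|_{r/p}\le p^{2wk}\|\tau\|_r$.

Let $e=[L_\Delta(s):L_\Delta]$. We may assume $u(s)\ne0$, and we take $r$ to be its valuation. Then $er\ge1$. Apart from a fixed finite set of $s$, the function $\varphi$ vanishes to order at least $T$ at each of the $e$ conjugates of $s$. Jensen's formula gives
\[
Ter(1-1/p)\le\log_p\frac{\|\varphi\|_{r/p}}{\|\varphi\|_r}\le2wk+i_0r\le\frac{Ter}4+i_0r .
\]
Hence $e\le i_0$.
\end{proof}

\subsection{Proof of Proposition \ref{local}}

The field $\Q_p$ has finitely many extensions of each degree. By Lemma \ref{stepanov} it therefore suffices to show that $\mathcal Z$ meets only finitely many residue discs.

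Work on an open set with an \'etale coordinate $u$ and a splitting $W=\bigoplus W^i$. Write $t^0$ for the component of $t$ in $W^0$. Let $\theta$ be the part of degree $-1$ of the matrix of $\nabla=\nabla_{d/du}$. A superscript $(p)$ raises all entries to the $p$-th power. Horizontality of $\Phi$ gives, modulo $p$,
\begin{equation}\label{cartier}
\nabla(Ay)=A\bigl(y'+u^{p-1}\theta^{(p)}y\bigr).
\end{equation}
So the subbundle $U=A(\bigoplus_{i<0}W^i)$ and the nilpotent operator $\psi=A\theta^{(p)}A^{-1}$ are horizontal.

The subbundle $U$ is induced by the conjugate filtration on $V$, which is also horizontal. The flags not opposite to this filtration form a hypersurface of fixed degree in $\check D$. Here compatibility with the determinant ensures that $\check D$ is the component containing the opposite flags. By Lemma \ref{dense}, the Hodge flag is generically opposite. After shrinking the open set we thus have $W=F^0\oplus U$ modulo $p$.

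Let $s\in\mathcal Z$ lie over this open set, with section $t$. Discarding finitely many discs, we may assume by Lemma \ref{stepanov} that the ramification index of $s$ is less than $p-1$.

\emph{Unramified points.} Scale $t$ so that $t(s)$ is primitive, with reduction $\bar t$. Evaluate $t(u)=\Phi(u)t^\sigma(u^p)$ at $s$, and expand about $\sigma(u(s))$, which is congruent to $u(s)^p$ modulo $p$. The $i$-th derivative of $t$ at $s$ lies in $F^{-i}$, and only its component in $W^{-i}$ survives modulo $p$. We obtain
\begin{equation}\label{unram}
\bar t=A\exp(\beta\theta^{(p)})(\bar t^{\,0})^{(p)}\quad\text{for some }\beta\in\bar\F_p .
\end{equation}

\emph{Ramified points.} Scale $t$ so that its value at the Teichm\"uller point of the disc is primitive, with reduction $\bar t$. All derivatives of $t$ are integral at this point.

The components of $t$ of negative degree vanish at $s$ and at an inertia conjugate $s'\ne s$. Both points lie at distance less than $p^{-1/(p-1)}$ from the center. So these components and their first derivatives vanish modulo $p$ at the center. This says that $\bar t\in F^0$ and
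\begin{equation}\label{ram}
\theta\,\bar t^{\,0}=0 .
\end{equation}

In both cases the equation $\Phi t=t$ gives
\[
0\ne\bar t\in F^0,\qquad\bar t-A(\bar t^{\,0})^{(p)}\in U .
\]
Since $W=F^0\oplus U$, these conditions define a scheme that is \'etale over the curve modulo $p$.

Suppose that infinitely many discs meet $\mathcal Z$. Then \eqref{unram} or \eqref{ram} holds at a generic point $\bar t$ of this scheme. Its field $\F$ is separable over $\bar\F_p(S)$.

If \eqref{ram} holds, then $\nabla\bar t\in F^0\cap U=0$. Otherwise the component of degree $-1$ of \eqref{unram} shows that $\beta\in\F$, and \eqref{cartier} gives $\nabla\bar t=(u^{p-1}+\beta')\psi\bar t$. In either case the Taylor expansion of $\bar t$ has the form $\exp(\eta(\epsilon)\psi)\bar t$. So $(\eta(\epsilon),F(\epsilon))$ is a point of the scheme
\[
I=\{(\eta,F)\in\mathbb A^1\times\check D:\ \exp(\eta\psi)\bar t\in F^0W\}.
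\]

By Lemma \ref{codim}, $\dim I<\dim\check D$. Hence some non-zero form on $\check D$ vanishes on the scheme $I$. The pairs $(\psi,\bar t)$ vary in a scheme of finite type over $\Z$, so by Noetherian induction the degree of this form can be bounded independently of $p$. This contradicts Lemma \ref{dense}. \qed

\subsection{The dimension of the local locus}

Suppose that the local Galois Lie algebra at $s$ lies in a special subalgebra $\m$. The orthogonal projector onto $\m$, minus its scalar part, is a non-zero invariant vector in $W_s$. Hence $s\in\mathcal Z$.

By (B), the corresponding section $t$ defines a special subalgebra $\m(t)$ of the de Rham realization of $\g$, with the same $n$ and $c$. The Hodge filtration is an exact tensor filtration, so it is split by a Hodge element of $\m(t)$ \cite[IV.2]{saavedra}. This has two consequences.

First, the Hodge flag at $s$ lies in $\check D_{\m(t)}$. Second, since $\g/\m$ is self-dual,
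\begin{equation}\label{weight}
\text{the Hodge--Tate weight $0$ has multiplicity at most $n-2c$ in $\g/\m$.}
\end{equation}

\begin{lemma}\label{dimension}
For fixed $n$ and $c$, these points $s$ lie in a compact analytic subset of $S'(L)$ of dimension at most $n/c$ over $\Q_p$.
\end{lemma}

\begin{proof}
Take $L$ Galois over $\Q_p$. Fix a residue disc $\Delta$ and put $k=\lfloor n/c\rfloor+1$. Let $\iota_1,\dots,\iota_k$ be distinct automorphisms of $L$, extended to $\bar\Q_p$. Each $\iota_i$ defines an injective linear map from $T_\Delta\otimes\bar\Q_p$ to the horizontal sections on $\iota_i\Delta$.

The $t\in T_\Delta\otimes\bar\Q_p$ whose images all define special subalgebras with invariants $n,c$ form a constructible set of dimension at most $n$. For each such $t$, the product of the $\check D_{\m(\iota_it)}$ has codimension at least $kc>n$ in $\check D^k$. So the union of these products is not Zariski dense.

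The period map, on the other hand, has Zariski dense image on every small polydisc in $\prod\iota_i\Delta$. Membership in our union is a constructible condition on the matrices of the maps $t\mapsto\iota_it\bmod F^0$ and on the frames of the bundle $W$. These data are analytic on the whole discs, including boundary discs. So there is a non-zero analytic function on $\prod\iota_i\Delta$ that vanishes at $(\iota_1s,\dots,\iota_ks)$ for all our points $s$.

Impose this equation for every choice of $\iota_1,\dots,\iota_k$. The solution set contains no $\Q_p$-manifold of dimension $k$. Indeed, some $k$ of the functions $\iota(u)$ would be independent on such a manifold, and the corresponding function would vanish identically.
\end{proof}

\section{Lower bounds and finiteness}

We keep $p$ as in Section 4 and return to the tower. Fix a place $v\mid p$ of its base field. Enlarge $L$ so that it contains $K_v$ and so that all lifts of $\mathcal Z$ lie in $Y_0(L)$. Let $\g_{s,p}$ lie in a special subalgebra $\m$, and put $n_0=n-2c$.

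\subsection{Clustering of conjugates}

\begin{lemma}\label{sheets}
Over any one disc in $Y_0$, the number of distinct discs $B_v(y)$ with $y\in D$ is $O(p^{j(m+n_0)})$.
\end{lemma}

\begin{proof}
Fix one such $y$, lift it to the whole tower, and let $\rho:\Gal(\bar L/L)\to\M$ be its local representation. Any other of our discs has the form $gB_v(y)$. The Galois group acts on the discs as it acts on the fiber through $y$. It follows that $g^{-1}\M$ is fixed by $\rho$ modulo $p^j$.

Let $\sigma_1,\dots,\sigma_k$ generate $\Gal(\bar L/L)$ topologically. The exponential on a complement of $\m\cap\mathfrak L$ identifies $\G/\M$ with $\Z_p^n$. By the Campbell--Hausdorff formula,
\[
\Psi(\xi)=\bigl(\rho(\sigma_i)\xi-\xi\bigr)_i
\]
is given by power series over $\Z_p$. We have $\Psi(0)=0$, and the kernel of $d\Psi(0)$ is the space of invariants in $\g/\m$.

The pairs $(\rho,\m)$ lie in a compact space. The characteristic polynomial of the Sen operator is continuous in the representation \cite{bc}. By \eqref{weight}, the invariants in $\g/\m$ therefore have dimension at most $n_0$ for every limit of such pairs. Hence $d\Psi(0)$ always has a minor of size $n-n_0$ and valuation at most $C$, with $C$ uniform.

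Consider the solutions of $\Psi(\xi)\equiv0\bmod p^j$ in $p^{C+1}\Z_p^n$. The $n_0$ coordinates outside the minor determine the others modulo $p^{j-C}$. So there are $O(p^{jn_0})$ solutions modulo $p^j$, and each accounts for $p^{jm}$ discs.

Finally, the discs fall into boundedly many orbits under $\exp(p^{C+1}\mathfrak L)$. We apply the count to each orbit that meets $D$, with $y$ chosen in that orbit.
\end{proof}

\begin{prop}\label{lower}
Put $\alpha=(2c-1-\vartheta n/c)/n$. Then
\[
d^{\,\alpha}\ll(h+\log 2d)(\log2d)^2 .
\]
\end{prop}

\begin{proof}
We may assume that $d$ is large and that $h\le d$. Let $j$ be least with $p^{jn}\ge d$, so that $\deg D\le p^{j\gamma}$.

Define the \emph{depth} of $y\in D$ as $-\log_p$ of the $v$-adic chordal distance from $x(y)$ to $\B$. The average depth is $O(h)$. By dyadic subdivision there is a subset $D'\subset D$ with $|D'|\gg\deg D/j$ of one of two kinds:
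\begin{enumerate}
\item[(i)] $D'$ consists of the points of depth at most $\Lambda:=p^j$;
\item[(ii)] $D'$ consists of the points of depth in $[\Lambda,2\Lambda)$, for some $\Lambda\ge p^j$.
\end{enumerate}
In both cases the depth takes $O(\Lambda)$ values on $D'$.

In a subanalytic family of subsets of $\Z_p^a$ of dimension at most $e$, each member meets $O(p^{ie})$ residue classes modulo $p^i$, uniformly in the family \cite{ccl}. Apply this to the image under $x$ of the set in Lemma \ref{dimension}, rescaled about the points of $\B$. For each depth, the discs $x(B_v(y))$ then number $O(p^{j\vartheta n/c})$. By Lemma \ref{sheets}, the number of distinct discs $B_v(y)$ with $y\in D'$ is
\[
O(\Lambda R),\qquad\text{where } R=p^{j(\vartheta n/c+m+n_0)}.
\]

We now define a function $\phi\ge0$ on the Berkovich curve of $Y_j$ at $v$.

In case (i), take for each $B_v(y)$ the function that is $1$ on this disc and falls to $0$, linearly in the logarithm of the radius, at radius $r_{v,j}\delta_v(x(y))$. It has Dirichlet energy $O(1)$. Let $\phi$ be the maximum of these functions.

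In case (ii), each $B_v(y)$ lies in one of the discs of Lemma \ref{discs}(2). On each such disc that meets $D'$, let $\phi$ rise linearly from $0$ at depth $\Lambda/2$ to $1$ at depth $\Lambda$, and stay equal to $1$ beyond. Put $\phi=0$ elsewhere. The disc has degree $O(p^j)$ over the $x$-line, so it contributes energy $O(p^j/\Lambda)$.

In both cases $\phi$ is invariant under the Galois group of $K_v$ and has energy $O(p^jR)$. It equals $1$ at the boundary of $B_v(y)$ for each $y\in D'$, and it vanishes over the Gauss point.

Let $Q$ be the vertical adelic divisor defined by $\phi$. Then $\deg Q=0$, $\bar A\cdot Q=0$, $|Q^2|\ll p^jR$ and $\bar D\cdot Q\gg\deg D/j$. Lemma \ref{index} gives
\[
\deg D\ll j^2(h+j)\,p^jR .
\]
As $\deg D=dp^{jm}$ and $p^{jn}\ll d$, this is the assertion.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

The large primes that split completely in the field of Section 4 have positive density. The integers $m$, $c$ and $z$ are at most $\gamma$. So for $p$ large, \eqref{strong} remains strict when $n/c$ is replaced by $\vartheta n/c$.

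For a strongly exceptional point, the exponent in Proposition \ref{lower} then exceeds the exponent in Theorem \ref{height}. Hence $d$ is bounded. By Theorem \ref{height} the height is bounded too, and Northcott's theorem gives finiteness. \qed

\section{Some cases of the Zilber--Pink conjecture}

\subsection{Arbitrary degenerations}

Let $N$ be the logarithm of the unipotent part of the local monodromy at $s_0$, and let $\nu$ be the dimension of its adjoint orbit. The decomposition group normalizes the line through $N$. Hence $z\le\gamma-\nu+1$, whatever the arithmetic of the degenerate fiber.

\begin{cor}\label{small}
Take an admissible family with $w$ odd and $\dim V\ge20$, and let $p$ be as in Theorem \ref{main}. Then $\g_{s,p}$ lies in a special subalgebra of dimension at most $\nu/7$ for only finitely many $s\in S(\bar\Q)$.
\end{cor}

\begin{proof}
We have $20\le\dim V\le\nu\le\gamma$ and $\gamma\ge210$. The left side of \eqref{strong} is at most
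\[
\frac{2m}{\nu-1-m}<0.36 .
\]
Since $w$ is odd, a Hodge element has at least $\gamma/4$ positive eigenvalues on $\g$. So $c\ge\gamma/4-m/2$. As $m\le\gamma/7$, this gives $n/c<5$. The right side of \eqref{strong} is then at least
\[
\frac{\gamma/2-m-6}{\gamma-m}\ge\frac5{12}-\frac7\gamma>0.38 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{ag}]
A finite cover of $Z$ carries an abelian scheme. Its monodromy is Zariski dense in $\mathrm{Sp}_{2g}$, because $Z$ is Hodge generic. Its local monodromy at a point over the boundary has infinite order. So the family is admissible, with $w=1$ and $\nu\ge2g$.

Let $\End(A_s)=\Z$. By Faltings' theorems, $\g_{s,p}$ is semisimple and acts absolutely irreducibly. It is therefore either $\g_{\Q_p}$ or special. Its rank does not depend on $p$, and if that rank is $g$ then the adelic image is open \cite{serre}.

Otherwise we use Pink's description of the Galois group at a set of primes of density one \cite[Theorem 5.13 and Proposition 4.7]{pink}. There are two possibilities. The representation may be a tensor product of at least three factors of equal dimension. Or the group is simple and acts through a middle exterior power or a spin representation. In both cases the rank is $O(g^{1/3})$.

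Hence $\dim\g_{s,p}=O(g^{2/3})$ for our fixed $p$, with an absolute constant. For $g\ge g_0$ this is at most $2g/7$, and Corollary \ref{small} applies.
\end{proof}

\subsection{Hypersurfaces}

Fix $w\ge2$ and let $k$ tend to infinity. Let $a=\binom{k+w+1}{w+1}$ be the number of monomials, and let $h_0=\binom{k-1}{w+1}$ be the geometric genus. Then
\begin{equation}\label{sizes}
a\sim h_0\sim\frac{k^{w+1}}{(w+1)!},\qquad\dim V\sim k^{w+1}.
\end{equation}
For large $k$ every Hodge number of $V$ is at least $h_0$, and $h^{1,1}\ge2h_0$ when $w=2$.

\begin{lemma}\label{limit}
At a tropically smooth degeneration the local monodromy has infinite order, and $z_p\le a+1+2^w$ for every odd prime $p$.
\end{lemma}

\begin{proof}
Put $o_\alpha=\mathrm{ord}_{s_0}a_\alpha$, and consider the hypersurface
\[
\sum_\alpha c_\alpha q^{o_\alpha}x^\alpha=0\quad\text{over }\Z[c_\alpha^{\pm1}][[q]][q^{-1}].
\]
The triangulation is unimodular. So the term of lowest order in $q$ of the principal determinant is a monomial with coefficient $\pm1$ \cite[Ch.~10, Theorem 1.4]{gkz}. Hence this hypersurface is smooth.

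Our family near $s_0$ is a pullback of this one. By Abhyankar's lemma, the fundamental group of $\Q[c_\alpha^{\pm1}][[q]][q^{-1}]$ is $\hat\Z(1)^{a+1}\rtimes\Gal(\bar\Q/\Q)$. So $z_p\le a+1+z'$, where $z'$ is the dimension of the image of $\Gal(\bar\Q/\Q)$ at the tangential base point with all $c_\alpha=1$. By smoothness over $\Z$, this last representation is unramified outside $p$.

After taking a root of $q$, toric subdivision gives a semistable model over $\Q$. Its strata are toric compactifications of products of tori and linear hyperplane complements, and their cohomology is of Tate type \cite{hk,ikmz}. By the weight spectral sequence, the graded pieces of the limit are sums of copies of $\Q_p(-i)$, with $0\le i\le w$. The piece of weight $0$ has rank $h_0>0$, so the local monodromy has infinite order.

By Soul\'e's theorem, $\dim H^1(\Z[1/p],\Q_p(i))\le1$ for $i\ge1$. So the unipotent part of the Galois Lie algebra is graded in degrees $1,\dots,w$, with at most one generator in each degree; see \cite{hm}. Its dimension is less than $2^w$, and therefore $z'\le2^w$.
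\end{proof}

\begin{lemma}\label{lie}
For $k$ large, every special subalgebra containing a Hodge element satisfies $c\ge h_0$ and $n/c\le C(w)$.
\end{lemma}

\begin{proof}
Grade $V=\bigoplus V^i$ and $\g=\m\oplus\m^\perp$ by a Hodge element of $\m$ that realizes $c$. The part of $\m^\perp$ of non-zero degree has dimension $2c$.

Let $\xi\in\m^\perp$ have degree $0$. Since $[\xi,\m]\subset\m^\perp$, the operator $\mathrm{ad}\,\xi$ has rank at most $4c$ on the part of $\g$ of non-zero degree. Let $\rho_i$ be the least rank of $\xi-\lambda$ on $V^i$, as $\lambda$ runs over the scalars. Then $\xi$ has rank at least $\rho_i\dim V^{i'}$ on $V^i\otimes V^{i'}$.

Identify $\g$ with $\mathrm{Sym}^2V$ or $\Lambda^2V$. For $i\ne0$, the summands $V^{\pm i}\otimes V^{i'}$ with $i'\ne\pm i$ give
\[
4c\ge2\rho_i(\dim V-2\dim V^i)\ge4\rho_ih_0 .
\]
For $i=0$, the summands $V^0\otimes V^{i'}$ with $i'\ne0$ give $4c\ge2\rho_0h_0$. Also $\rho_0\ne1$, because $\xi$ is skew on $V^0$.

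If some $\rho_i$ is non-zero for some $\xi$, it follows that $c\ge h_0$. Otherwise every $\xi$ is scalar on each $V^i$, and $n-2c\le w+1$. A proper subalgebra of $\g$ has codimension $n\ge\dim V-2$, so \eqref{sizes} again gives $c\ge h_0$.

In all cases $\rho_i\le2c/h_0$. The endomorphisms of $V^i$ that are a scalar plus a map of rank at most $\rho$ form a variety of dimension at most $1+2\rho\dim V^i$. Hence
\[
n-2c\le w+1+\frac{4c\dim V}{h_0},
\]
and \eqref{sizes} bounds $n/c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hyper}]
The family is admissible by Lemma \ref{limit}. Choose $p$ as in Theorem \ref{main}.

Suppose that a tensor power of $V_s$ contains an absolute Hodge class not fixed by $G$. The stabilizer of this class in $G$ is stable under the Cartan involution given by the Weil operator, so it is a proper reductive subgroup. The class is a Tate class over a finite extension of $K(s)$. So $\g_{s,p}$ lies in the Lie algebra of the stabilizer, and hence in a special subalgebra $\m$.

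By Lemma \ref{limit} and \eqref{sizes} we have $z\le(1+o(1))h_0$ and $z/n\le1/6+o(1)$. By Lemma \ref{lie},
\[
\Bigl(1-\frac zn\Bigr)\Bigl(2c-1-\frac nc\Bigr)\ge\Bigl(\frac53-o(1)\Bigr)h_0>z
\]
once $k\ge k_0(w)$. This implies \eqref{strong}. So $s$ is strongly exceptional at $p$, and by Theorem \ref{main} there are only finitely many such points.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{andre} Y. Andr\'e, \emph{G-functions and geometry}, Vieweg, 1989.
\bibitem{bku} G. Baldi, B. Klingler, E. Ullmo, On the distribution of the Hodge locus, \emph{Invent. Math.} 235 (2024).
\bibitem{beauville} A. Beauville, Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes, in \emph{Lecture Notes in Math.} 1194, 1986.
\bibitem{bc} L. Berger, P. Colmez, Familles de repr\'esentations de de Rham et monodromie $p$-adique, \emph{Ast\'erisque} 319 (2008).
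\bibitem{bz} E. Bombieri, U. Zannier, A note on heights in certain infinite extensions of $\Q$, \emph{Rend. Lincei Mat. Appl.} 12 (2001).
\bibitem{bost} J.-B. Bost, Potential theory and Lefschetz theorems for arithmetic surfaces, \emph{Ann. Sci. \'ENS} 32 (1999).
\bibitem{buium} A. Buium, Geometry of $p$-jets, \emph{Duke Math. J.} 82 (1996).
\bibitem{ct} A. Cadoret, A. Tamagawa, A uniform open image theorem for $\ell$-adic representations II, \emph{Duke Math. J.} 162 (2013).
\bibitem{ccl} R. Cluckers, G. Comte, F. Loeser, Non-archimedean Yomdin--Gromov parametrizations and points of bounded height, \emph{Forum Math. Pi} 3 (2015).
\bibitem{do1} C. Daw, M. Orr, Unlikely intersections with $E\times$CM curves in $\mathcal A_2$, \emph{Ann. Sc. Norm. Super. Pisa} 22 (2021).
\bibitem{do2} C. Daw, M. Orr, The large Galois orbits conjecture under multiplicative degeneration, arXiv:2306.13463.
\bibitem{dr} B. Dwork, P. Robba, On natural radii of $p$-adic convergence, \emph{Trans. AMS} 256 (1979).
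\bibitem{faltings1} G. Faltings, Crystalline cohomology and $p$-adic Galois representations, in \emph{Algebraic analysis, geometry, and number theory}, Johns Hopkins, 1989.
\bibitem{faltings2} G. Faltings, Almost \'etale extensions, \emph{Ast\'erisque} 279 (2002).
\bibitem{gkz} I. Gelfand, M. Kapranov, A. Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.
\bibitem{hm} R. Hain, M. Matsumoto, Weighted completion of Galois groups and Galois actions on the fundamental group of $\mathbb P^1-\{0,1,\infty\}$, \emph{Compositio Math.} 139 (2003).
\bibitem{hk} D. Helm, E. Katz, Monodromy filtrations and the topology of tropical varieties, \emph{Canad. J. Math.} 64 (2012).
\bibitem{ikmz} I. Itenberg, L. Katzarkov, G. Mikhalkin, I. Zharkov, Tropical homology, \emph{Math. Ann.} 374 (2019).
\bibitem{km} N. Katz, W. Messing, Some consequences of the Riemann hypothesis for varieties over finite fields, \emph{Invent. Math.} 23 (1974).
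\bibitem{klingler} B. Klingler, Hodge loci and atypical intersections: conjectures, preprint, 2017.
\bibitem{kt} B. Klingler, S. Tayou, The Zilber--Pink conjecture for varieties not defined over $\bar\Q$, arXiv:2504.00865.
\bibitem{lv} B. Lawrence, A. Venkatesh, Diophantine problems and $p$-adic period mappings, \emph{Invent. Math.} 221 (2020).
\bibitem{openai} OpenAI, Effective Zilber--Pink for mixed Shimura varieties, preprint, 11 December 2026.
\bibitem{papas} G. Papas, Some cases of the Zilber--Pink conjecture for curves in $\mathcal A_g$, arXiv preprint, November 2022.
\bibitem{papas2} G. Papas, Unlikely intersections in the Torelli locus and the G-functions method, arXiv:2201.11240.
\bibitem{pink} R. Pink, $\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture, \emph{J. reine angew. Math.} 495 (1998).
\bibitem{saavedra} N. Saavedra Rivano, \emph{Cat\'egories tannakiennes}, Lecture Notes in Math. 265, 1972.
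\bibitem{serre} J.-P. Serre, \emph{\OE uvres IV}, Springer, 2000, nos.~133--137.
\bibitem{tsuji} T. Tsuji, $p$-adic \'etale cohomology and crystalline cohomology in the semi-stable reduction case, \emph{Invent. Math.} 137 (1999).
\bibitem{urbanik} D. Urbanik, Geometric G-functions and atypicality, preprint, 2023.
\bibitem{yz} X. Yuan, S.-W. Zhang, The arithmetic Hodge index theorem for adelic line bundles, \emph{Math. Ann.} 367 (2017).
\end{thebibliography}
\end{document}
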